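\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\covol}{covol}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Am}{\mathcal{A}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Smyth's conjecture for forms of higher degree}
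\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smyth conjectured, and Ellenberg and Hardt proved, that local conditions decide which linear relations can hold among Galois conjugates. We prove a theorem of this kind in every degree. A nonsingular form of degree $d$ in at least $d+3$ variables has a Zariski dense set of zeros with Galois-conjugate coordinates if and only if it satisfies an explicit condition at each place of $\Q$. We deduce this from a local-to-global principle for varieties swept out by lines.
\end{abstract}

\maketitle

\section{Introduction}

Can five distinct conjugates of an algebraic number satisfy
\begin{equation}
c\,\theta_1^2+\sum_{1\le i<j\le 5}\theta_i\theta_j=0
\label{eq:example}
\end{equation}
with $c=5$? What about $c=7$? Call $(\theta_1,\ldots,\theta_n)$ a \emph{conjugate point} over a number field $k$ if the $\theta_i$ are nonzero algebraic numbers, all conjugate to one another over $k$. They need not be distinct, and they need not fill out a Galois orbit. When no field is named we mean $k=\Q$. The general problem is to decide which homogeneous equations $F(x_1,\ldots,x_n)=0$ can be solved in conjugate points.

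There is a simple obstruction. Fix an absolute value on $\bar\Q$. Among the conjugates of $\theta_i$ there is a largest one, and some automorphism of $\bar\Q$ carries $\theta_i$ to it. So for every $i$ and at every place, $F$ must have a nonzero root whose $i$th coordinate is at least as large as the others. For a linear form $\sum a_ix_i$ this says that the $a_i$ obey the triangle inequalities at every place. Smyth \cite{Smy86} conjectured that for linear forms nothing more is needed. Hardt and Yin \cite{HY22} proved the analogue over $\F_q(t)$, and Ellenberg and Hardt \cite{EH25} proved the conjecture itself. They viewed it as a Hasse principle for equations in random variables, and asked what happens to such principles in higher degree.

Nonlinear relations among conjugates have been studied by Baron, Drmota and Ska{\l}ba \cite{BDS95} and by Girstmair \cite{Gir97}. Multiplicative relations, which become linear after taking logarithms, are treated in \cite{Smy86} and \cite{Dub07}. A diagonal equation $\sum a_ix_i^d=0$ also reduces to the linear case, by extracting $d$th roots. Outside such special families we know of no earlier criterion for solubility, even for quadratic forms.

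Two things make the nonlinear problem different. First, the linear theory produces conjugate points by adding up rational solutions with algebraic coefficients, and solutions of a nonlinear equation cannot be added. Second, a large number of variables does not obviously help. If we look for $\theta$ in a given Galois field of degree $N$, then $F(\sigma_1\theta,\ldots,\sigma_n\theta)=0$ is a system of $N$ homogeneous equations in $N$ rational unknowns, however large $n$ may be.

Nevertheless, the obstruction above is essentially the only one.

\begin{thm}
\label{th:main}
Let $F\in\Z[x_1,\ldots,x_n]$ be a nonsingular form of degree $d\ge2$ whose coefficients have no common factor, and suppose $n\ge d+3$. Then the conjugate points are Zariski dense in the hypersurface $F=0$ if and only if both of the following hold.
\begin{itemize}
\item For every prime $p$ and every $i$, the form $F$ is not congruent modulo $p$ to a multiple of $x_i^d$.
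\item For every $i$, the form $F$ has a complex zero with $|x_i|>|x_j|$ for all $j\ne i$.
\end{itemize}
In that case the conjugate points are also dense for the complex topology.
\end{thm}

If the first condition fails, or if the second fails even for nonzero roots with $\ge$ in place of $>$, then there are no conjugate points at all.

\begin{exmp}
Take $c\in\Z$ in \eqref{eq:example}. The only condition in doubt is the complex one for $i=1$. By the Grace--Walsh--Szeg\H{o} theorem, it holds exactly when $c+4z+6z^2$ has a root with $|z|<1$. So conjugate points are dense if and only if $-10<c<6$, and in particular there are solutions in distinct conjugates when $c=5$. The same argument with the closed disc shows that there are no conjugate points when $c<-10$ or $c>6$. In the two boundary cases they exist but are not dense: for $c=-10$ we have $(1,1,1,1,1)$, and for $c=6$ we have $(\theta,\bar\theta,\bar\theta,\bar\theta,\bar\theta)$ with $\theta=1+\sqrt{-2}$.
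\end{exmp}

\begin{rem}
The hypothesis $n\ge d+3$ cannot be weakened to $n\ge d+2$. The nonsingular form $x_1x_2-2x_3x_4$ satisfies both conditions, but taking norms shows that it has no conjugate zero. We do not know whether the bound is sharp for each $d>2$.
\end{rem}

\begin{rem}
The proof of sufficiency also applies to a linear form with $n\ge3$ nonzero coefficients. The two conditions are then Smyth's, with the archimedean inequalities strict. When one of those inequalities is an equality there is a solution with all $\theta_i=\pm1$. So the theorem of Ellenberg and Hardt is the case $d=1$ of our argument, which does not assume it.
\end{rem}

\subsection{Outline of the proof}
The projective hypersurface $F=0$ is swept out by lines, and on a line solutions \emph{can} be added. We therefore look for a line, defined over a large number field $K$, which contains many conjugate points. The automorphisms relating the $\theta_i$ are allowed to act nontrivially on $K$, and so to move the line.

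Below we state the general local-to-global principle from which Theorem~\ref{th:main} follows. In section~\ref{s:local} we show how to verify its local hypotheses for a hypersurface. In section~\ref{s:plane} we give conditions, one for each place, under which a given line contains many conjugate points. These are much more restrictive than the conditions on $F$. At an archimedean place they impose $n$ real equations on a $2\times2$ Hermitian matrix, and so cannot be arranged by approximation. We get around this by taking $K$ to be a CM field. Complex conjugation is then an automorphism of $K$, and the equations define an algebraic variety.

That variety is studied in section~\ref{s:config}. It parametrizes configurations of lines indexed by the edges of a finite hypergraph. When the hypergraph has large girth, we show that the variety is irreducible, and that the $p$-adic condition holds even if a few of the lines have bad reduction. Thus at almost every prime we only have to avoid a subset of codimension two. In section~\ref{s:global} we use a theorem of Moret-Bailly to find a totally real point meeting all the conditions at once. Section~\ref{s:proof} deduces Theorem~\ref{th:main}.

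\subsection{A local-to-global principle for conjugate points}

A finite nonempty family of $n$-tuples is \emph{balanced} if the multiset formed by its $i$th coordinates does not depend on $i$. Suppose finitely many tuples carry positive real weights with equal marginals. The weights satisfy homogeneous linear equations with rational coefficients, so they can be replaced by positive integers. Hence these tuples, suitably repeated, form a balanced family.

Let $k$ be a number field and let $Z\subset\A^n_k$, with $n\ge3$, be a geometrically irreducible closed cone. For a place $v$ of $k$ and $x\in\bar k_v^{\,n}$, put $|x|=(|x_1|_v,\ldots,|x_n|_v)$, and let
\[
\Am_v=\{\,|x| : x\in Z(\bar k_v),\ x_1\cdots x_n\ne0\,\}\subset\R_{>0}^n.
\]
In logarithmic coordinates this is the amoeba of $Z$ at $v$. The Galois orbit of a conjugate point is a balanced family. So if $Z$ has a conjugate point, then every $\Am_v$ contains a balanced family.

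This is a form of local solubility in the non-deterministic sense of \cite{EH25}. Indeed, lift a balanced family in $\Am_v$ to points of $Z$ over a finite extension of $k_v$, choose one at random, and multiply it by a Haar-random scalar of absolute value $1$. The result is a compactly supported random point of $Z$ whose coordinates are equal in distribution.

From now on we work with cones, so a projective line becomes a \emph{plane}, by which we always mean a two-dimensional linear subspace.

\begin{defn}
A plane is \emph{transverse} if the coordinates $x_1,\ldots,x_n$ are pairwise linearly independent on it, that is, if all its Pl\"ucker coordinates are nonzero. The cone $Z$ is \emph{swept out by planes} if there is a geometrically irreducible, locally closed $k$-subvariety $\FF$ of the Grassmannian, consisting of transverse planes, whose union is a Zariski dense subset of $Z$.
\end{defn}

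\begin{thm}
\label{th:hasse}
Let $k$ be a CM field, and suppose $Z$ is swept out by planes. Suppose that
\begin{itemize}
\item for every finite place $v$, the set $\Am_v$ contains a balanced family;
\item for every archimedean place $v$, the interior of $\Am_v$ contains a balanced family.
\end{itemize}
Then the conjugate points over $k$ are Zariski dense in $Z$.

Moreover, fix an embedding $k\subset\C$ and an open set $O\subset Z(\C)$. If the family at the corresponding place has a member in the interior of $|O|$, then $O$ contains a conjugate point.
\end{thm}

Apart from the word ``interior,'' the local hypotheses are necessary for the existence of even one conjugate point. The cone may be singular and need not be a hypersurface. A cone over $\Q$, or over any totally real field, can be treated by adjoining $\sqrt{-1}$.

Our method leaves the following open.

\begin{question}
Does Theorem~\ref{th:hasse} hold over every number field? Is there a cone, not swept out by planes, which satisfies its local hypotheses but has no conjugate points?
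\end{question}

We will use two standard facts without comment. A nonempty Zariski open subset of an irreducible variety over $\bar k_v$ is dense for the $v$-adic topology, and the same is true for the real points of a smooth irreducible real variety. A smooth morphism induces an open map on $\bar k_v$-points and on real points.

\section{Balanced families over local fields}
\label{s:local}

For a hypersurface, one point for each coordinate is enough to guarantee a balanced family.

\begin{prop}
\label{pr:local}
Let $Z\subset\A^n_k$ be a hypersurface swept out by planes, and let $v$ be a place of $k$. Suppose that for each $i$ there is $x\in Z(\bar k_v)$ with $|x_i|>|x_j|$ for all $j\ne i$. Then $\Am_v$ contains a balanced family. If $v$ is archimedean and $O\subset Z(\C)$ is a nonempty open set, the family can be chosen in the interior of $\Am_v$, with a member in the interior of $|O|$.
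\end{prop}

The last part of the proof is a one-variable case of the positivity argument of Einsiedler, Mouat and Tuncel \cite{EMT03}.

\begin{proof}
Suppose first that $v$ is archimedean. We claim that $x\mapsto|x|$ is a submersion on a dense open subset of $Z(\C)$. Let $F$ be an irreducible equation for $Z$, and let $Z^\circ$ be the connected manifold of smooth points with nonzero coordinates. The map fails to be a submersion at $x\in Z^\circ$ exactly when some nonzero real combination $\sum c_i\,dx_i/x_i$ vanishes on the tangent space. This says that $(x_1\partial_1F:\cdots:x_n\partial_nF)$ is a real point of $\P^{n-1}$. If that happened on an open set, this holomorphic map would be constant, and a single nonzero form $\sum c_i\,dx_i/x_i$ would vanish on all of $Z^\circ$. But on a transverse plane in $Z$ meeting $Z^\circ$, the form has residue $c_i$ along $x_i=0$. This proves the claim.

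If $v$ is archimedean, put $\beta=2$, and let $S$ be the set of $\xi\in\Q^n$ such that $\beta^\xi=(\beta^{\xi_i})_i$ lies in the interior of $\Am_v$. If $v$ lies over $p$, put $\beta=p$, and let $S$ be the set of $\xi\in\Q^n$ with $\beta^\xi\in\Am_v$. In both cases $S$ is stable under adding rational multiples of $\one=(1,\ldots,1)$, and the closure of $\beta^S$ contains $|x|$ for every $x\in Z(\bar k_v)$.

For $\xi\in S$ define
\[
a_\xi(t)=\frac{t+1}{t-1}\left(\frac{(t^{\xi_1},\ldots,t^{\xi_n})}{t^{\xi_1}+\cdots+t^{\xi_n}}-\frac{\one}{n}\right).
\]
This extends to a continuous map from $[0,\infty]$ to the hyperplane $\one^\perp\subset\R^n$. We claim that for each $t\in[0,\infty]$, every vector of $\one^\perp$ is a nonnegative combination of the $a_\xi(t)$. If not, there is a nonzero $c\in\one^\perp$ with $\langle c,a_\xi(t)\rangle\ge0$ for all $\xi\in S$. There are three cases.
\begin{itemize}
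\item Suppose $t\le1$. Choose $j$ with $c_j>0$. A transverse plane contains a point whose only zero coordinate is $x_j$, so within $S$ we can let $\xi_j\to-\infty$ while the other coordinates stay bounded. Then $\langle c,a_\xi(t)\rangle$ tends to $\frac{t+1}{t-1}c_j<0$ if $t<1$. If $t=1$ it equals $\frac2n\langle c,\xi\rangle$, which tends to $-\infty$.
\item Suppose $t=\infty$. Choose $i$ with $c_i<0$, and $\xi$ whose $i$th coordinate is strictly the largest. Then $\langle c,a_\xi(t)\rangle=c_i<0$.
\item Suppose $t=\beta^s$ with $0<s<\infty$. Then $\sum c_i|x_i|^s\ge0$ on all of $Z(\bar k_v)$. If only one $c_i$ is negative, this fails at a point where $|x_i|$ is strictly the largest. If $c_i$ and $c_j$ are both negative, it fails at a nonzero point of $Z$ supported on the coordinates $i$ and $j$. Such a point exists because every binary form has a nontrivial zero over $\bar k_v$.
\end{itemize}
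Each case is a contradiction, so the claim holds.

For a finite set of vectors, the property of positively spanning $\one^\perp$ is open. By compactness, one finite set $S_0\subset S$ works for all $t\in[0,\infty]$. In the archimedean case we add to $S_0$ an element $\xi^0$ with $\beta^{\xi^0}$ in the interior of $|O|$. Let $q$ be a common denominator for $S_0$ and put $t=u^q$. The $a_\xi$ are now rational functions of $u$ without poles on $[0,\infty]$. They define a surjection $\R^{S_0}\to\one^\perp$ for each $u$, so the orthogonal projection $\Pi(u)$ onto its kernel is also rational and without poles there.

For each $u$ the kernel contains a vector with positive entries. Using $\Pi$ and a partition of unity, we can choose such a vector continuously in $u$. Approximate it uniformly by polynomials in $1/(1+u)$ and apply $\Pi$. This gives a relation among the $a_\xi$ whose coefficients are rational functions, positive on $[0,\infty]$. Clearing denominators, we obtain real polynomials $f_\xi$, positive on $(0,\infty)$, such that
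\[
\sum_{\xi\in S_0}f_\xi(u)\,u^{q\xi_i}
\]
is independent of $i$. By P\'olya's theorem \cite{Pol28}, after multiplying by a high power of $1+u$ we may assume that all the $f_\xi$ have nonnegative coefficients.

Give the point $\beta^{\xi+(j/q)\one}$ a weight equal to the coefficient of $u^j$ in $f_\xi$. The marginals of this weighting are equal, so we obtain a balanced family. In the archimedean case it contains a multiple of $\beta^{\xi^0}$, and we rescale the whole family so that it contains $\beta^{\xi^0}$ itself.
\end{proof}

\section{The case of a single plane}
\label{s:plane}

\subsection{Balanced families in lattices}

We need a linear result which allows many relations among the coordinates, and allows the coordinates to be vectors. The plan is that of \cite{EH25}: start from the lattice points in a large ellipsoid, and correct the imbalance, treating the boundary and the interior separately. We use a smooth cutoff, which makes the imbalance small enough to be corrected directly.

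\begin{prop}
\label{pr:lattice}
Let $\Lambda$ and $W$ be full lattices in nonzero Euclidean spaces $\Lambda_\R$ and $W_\R$, and let $\pi_1,\ldots,\pi_n:\Lambda\to W$ be surjective homomorphisms. Suppose that
\begin{itemize}
\item for every $i$, the norm on $W_\R$ is the quotient norm defined by $\pi_i$;
\item for $i\ne j$, the map $(\pi_i,\pi_j):\Lambda_\R\to W_\R\oplus W_\R$ is surjective.
\end{itemize}
Then there are $x^1,\ldots,x^N\in\Lambda$, spanning $\Lambda_\R$, such that the tuples $(\pi_1x^j,\ldots,\pi_nx^j)$ form a balanced family.
\end{prop}

We regard a finitely supported function on $W$ as an element of the group ring $\R[W]$, and write $[y]$ for the point mass at $y$. Fix a basis $y_1,\ldots,y_s$ of $W$ and put $t_a=[y_a]$. The following lemma is division with remainder, with control of the supports.

\begin{lem}
\label{le:division}
Let $Q$ be a nonconstant real polynomial all of whose roots are roots of unity. There are a finite set $W_0\subset W$ and a constant $C$ such that for every $y\in W$ we can write
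\[
[y]=f_0+\sum_{a=1}^sQ(t_a)f_a,
\]
where $f_0$ is supported on $W_0$, the other $f_a$ are supported in the ball of radius $\|y\|+C$, and all have $\ell^1$ norm at most $C(1+\|y\|)^C$.
\end{lem}

\begin{proof}
Let $I$ be the ideal generated by the $Q(t_a)$. The quotient $\R[W]/I$ has a basis indexed by a finite set $W_0\subset W$. Let $\rho(y)$ be the function on $W_0$ congruent to $[y]$ modulo $I$. Each $t_a$ acts on the quotient with eigenvalues of absolute value $1$, so $\rho(y)$ grows at most polynomially in $\|y\|$.

Choose a path $0=u_0,u_1,\ldots,u_l=y$ with steps $\pm y_a$, of length $O(\|y\|)$, which stays within a bounded distance of the segment from $0$ to $y$. Put $g_j=[u_j]\rho(y-u_j)$ for $j\le l$, and $g_{l+1}=[y]$. Then
\[
[y]=\rho(y)+\sum_{j=0}^{l}(g_{j+1}-g_j).
\]
The $j$th summand is $[u_j]$ times an element of $I$ of polynomial size, supported on a fixed finite set. The elements of $I$ with that support form a finite-dimensional space. Expressing a basis of this space in terms of the $Q(t_a)$, once and for all, gives the result.
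\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lattice}]
Extend each $\pi_i$ to a ring homomorphism $\R[\Lambda]\to\R[W]$, and put
\[
\partial\mu=(\pi_i\mu-\pi_1\mu)_{2\le i\le n}.
\]
We must find $\mu\ge0$ with $\partial\mu=0$ whose support spans $\Lambda_\R$.

The adjoint $\pi_i^*:W_\R\to\Lambda_\R$ is an isometric section of $\pi_i$. By the second hypothesis the images of $\pi_i^*$ and $\pi_j^*$ meet only in $0$. So there is $\epsilon>0$ such that $\|\pi_j\pi_i^*\|<1-2\epsilon$ whenever $i\ne j$. For each $y\in W$ choose $\lambda_i(y)\in\Lambda$ with $\pi_i\lambda_i(y)=y$ and $\lambda_i(y)=\pi_i^*y+O(1)$. Let $D$ be large, and call a function \emph{negligible} if its $\ell^1$ norm is $O_A(D^{-A})$ for every $A$.

Let $\varphi$ be a smooth radial function on $\Lambda_\R$, positive on the open unit ball and zero outside it, and put $\mu_0(x)=\varphi(x/D)$. Poisson summation on a fiber of $\pi_i$ gives, uniformly in $y\in W$,
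\[
(\pi_i\mu_0)(y)=\frac{\covol W}{\covol\Lambda}\int_{\ker\pi_i}\varphi\Big(\frac{\pi_i^*y+z}{D}\Big)\,dz+O_A(D^{-A}).
\]
The main term does not depend on $i$. So $\partial\mu_0$, which is supported in $\|y\|<D$, is negligible.

We first remove the imbalance near the boundary by adding mass. Put $m(y)=\max_i(\pi_i\mu_0)(y)$ and
\[
\mu_1=\mu_0+\sum_{i=1}^n\ \sum_{(1-2\epsilon)D<\|y\|<D}\big(m(y)-(\pi_i\mu_0)(y)\big)\,[\lambda_i(y)].
\]
For large $D$ and $j\ne i$, the points $\pi_j\lambda_i(y)$ in this sum have norm at most $(1-2\epsilon)D$. Thus $\mu_1\ge\mu_0$, and $\partial\mu_1$ is negligible and supported in $\|y\|\le(1-2\epsilon)D$.

Next we move the remaining imbalance to a bounded set. Choose $q\ge1$ such that $qW\subset\pi_i(\Lambda\cap\ker\pi_j)$ for all $i\ne j$, and choose $z_{ija}\in\Lambda\cap\ker\pi_j$ with $\pi_iz_{ija}=qy_a$. Put $Q(t)=(t^q-1)^{n-1}$ and
\[
\omega_{ia}=\prod_{j\ne i}([z_{ija}]-1)\in\R[\Lambda].
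\]
Then $\pi_i\omega_{ia}=Q(t_a)$, and $\pi_j\omega_{ia}=0$ for $j\ne i$. By Lemma~\ref{le:division},
\[
\pi_i\mu_1-\pi_1\mu_1=f_{i0}+\sum_aQ(t_a)f_{ia},
\]
where all the $f_{ia}$ are negligible, $f_{i0}$ is supported on $W_0$, and the others are supported in $\|y\|\le(1-2\epsilon)D+C$. Extend $\lambda_i$ linearly to a map $\R[W]\to\R[\Lambda]$, and put
\[
\nu_1=\sum_{i\ge2}\sum_{a\ge1}\omega_{ia}\,\lambda_i(f_{ia}).
\]
Then $\nu_1$ is negligible and supported in $\|x\|\le(1-\epsilon)D$, and $\partial(\mu_1-\nu_1)=(f_{i0})_i$.

The elements of the image of $\partial$ which are supported on $W_0$ form a finite-dimensional space independent of $D$. Fix a linear section of $\partial$ over that space. It gives a negligible $\nu_2$, with support in a fixed finite set, such that $\partial\nu_2=(f_{i0})_i$.

Now $\mu=\mu_1-\nu_1-\nu_2$ satisfies $\partial\mu=0$. On the ball $\|x\|\le(1-\epsilon)D$ the function $\mu_0$ is bounded below by a positive constant, so $\mu>0$ there for large $D$. Outside that ball $\mu=\mu_1\ge0$.
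\end{proof}

\subsection{Conjugate points on a plane}

A transverse plane $L$ is the column space of a unique $n\times2$ matrix $B$ whose first two rows form the identity matrix. We denote the rows of $B$ by $b_1,\ldots,b_n$. Over a CM field, a star denotes the conjugate transpose.

\begin{prop}
\label{pr:plane}
Let $K\supset k$ be a CM field, let $s_1,\ldots,s_n\in\Aut(K/k)$, and let $L\subset K^n$ be a transverse plane. Suppose the following.
\begin{enumerate}
\item There are $\tau\in K$ and a Hermitian matrix $h\in M_2(K)$, positive definite in every complex embedding, such that $b_ihb_i^*=s_i(\tau)$ for all $i$.
\item For each prime $p$ there is a positive function $r$ on the set of embeddings $\iota:K\to\bar\Q_p$ such that each plane $\iota L\subset\bar\Q_p^{\,n}$ contains a vector with $|x_i|=r(\iota s_i)$ for all $i$.
\end{enumerate}
Then $L\otimes_K\bar k$ is spanned by a $k$-vector space whose nonzero elements are conjugate points over $k$.
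\end{prop}

\begin{proof}
Define $\Q$-linear maps $\pi_i:L\to K$ by $\pi_i(x)=s_i^{-1}(x_i)$. Since $L$ is transverse, $(\pi_i,\pi_j)$ is an isomorphism for $i\ne j$. We supply the norms and lattices needed for Proposition~\ref{pr:lattice}.

The element $\tau$ is totally positive. For $y\in K$ and $a\in K^2$, put
\[
\|y\|^2=\Tr_{K/\Q}(y\bar y/\tau),\qquad\|Ba\|^2=\Tr_{K/\Q}(a^*h^{-1}a).
\]
In each complex embedding, the least value of $a^*h^{-1}a$ subject to $b_ia=z$ is $|z|^2/(b_ihb_i^*)$. So the squared quotient norm of $y$ under $\pi_i$ is $\Tr(s_i(y)\overline{s_i(y)}/s_i(\tau))$. This equals $\|y\|^2$, because automorphisms of a CM field commute with complex conjugation.

We also need a lattice $\Lambda\subset L$ with $\pi_i(\Lambda)$ independent of $i$. Any lattice has this property at all but finitely many primes, so it suffices to find a suitable $\Z_p$-lattice in $L\otimes_\Q\Q_p$ for each $p$. Let $H$ be a finite extension of $\Q_p$ containing every $\iota K$ and the coordinates of the vectors in (2). Then
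\[
L\otimes_\Q H=\bigoplus_\iota(\iota L)(H),\qquad K\otimes_\Q H=\bigoplus_\iota H,
\]
and $\pi_i$ sends the summand $\iota$ to the summand $\iota s_i$ by taking the $i$th coordinate. By (2), every $\pi_i$ maps the lattice
\[
\bigoplus_\iota\{x\in(\iota L)(H):|x_j|\le r(\iota s_j)\text{ for all }j\}
\]
onto $\bigoplus_\iota\{y:|y|\le r(\iota)\}$. The map $1\otimes\Tr_{H/\Q_p}$ is surjective and commutes with the $\pi_i$, so it carries this lattice to a lattice in $L\otimes_\Q\Q_p$ of the required kind.

Proposition~\ref{pr:lattice} now gives $x^1,\ldots,x^N$ spanning $L$, elements $c_1,\ldots,c_N\in K$, and permutations $\rho_i\in S_N$ such that $x_i^{\rho_i(j)}=s_i(c_j)$. We finish with a semilinear version of Smyth's construction \cite{Smy86}. By Hilbert's irreducibility theorem there is a polynomial of degree $N$ over $k$ whose Galois group over $K$ is $S_N$. Let $\gamma_1,\ldots,\gamma_N$ be its roots. Then $s_i$ extends to an automorphism $\sigma_i$ of $K(\gamma_1,\ldots,\gamma_N)$ with $\sigma_i\gamma_j=\gamma_{\rho_i(j)}$. For $f\in k[t]$, put $\theta=\sum_jc_jf(\gamma_j)$. Then
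\[
(\sigma_1\theta,\ldots,\sigma_n\theta)=\sum_jf(\gamma_j)\,x^j.
\]
These points form a $k$-vector space. Since the Vandermonde matrix of the $\gamma_j$ is invertible, they have the same span over $\bar k$ as the $x^j$.
\end{proof}

\section{Configurations of planes on hypergraphs}
\label{s:config}

In this section and the next we assume the hypotheses of Theorem~\ref{th:hasse}, and write $k_0$ for the maximal totally real subfield of $k$. We may replace $\FF$ by any nonempty open subset, so we take it to be smooth and affine. We fix an embedding $k\subset\C$ and an open set $O$ as in the second part of the theorem. For the first part, take $O=Z(\C)$.

\subsection{Planes with a Hermitian form}

Let $\NN$ be the $k_0$-variety whose points over a $k_0$-algebra $R$ are the pairs $(L,h)$, where $L\in\FF(R\otimes_{k_0}k)$ and $h$ is a Hermitian $2\times2$ matrix over $R\otimes_{k_0}k$. Thus $\NN=\Res_{k/k_0}\FF\times\A^4$ is smooth, affine and geometrically irreducible. Define
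\[
\delta:\NN\to\A^n,\qquad\delta_i(L,h)=b_ihb_i^*.
\]

At a real place of $k_0$, a real point of $\NN$ is a complex plane together with a complex Hermitian matrix. If $x=Ba\in L$, then $\delta(L,aa^*)=(|x_i|^2)_i$. The planes are dense in $Z(\C)$ and the amoeba has interior points, so $\delta$ is dominant.

Over an algebraically closed extension of $k_0$ there are two embeddings of $k$. A point of $\NN$ is then a triple $(L,L',h)$, where $L$ and $L'$ belong to the two conjugates of $\FF$ and $h$ is any $2\times2$ matrix. We have $\delta_i=b_ih(b_i')^T$. For fixed $L$ and $L'$, transversality shows that the $\delta_i$ are pairwise independent linear forms in $h$. If $x=Ba\in L$ and $x'=B'a'\in L'$, then
\begin{equation}
\delta(L,L',a(a')^T)=(x_ix_i')_i.
\label{eq:rankone}
\end{equation}

The function field of $\NN$ is generated by regular functions which are linear in $h$. Choose such functions $w_1,\ldots,w_m$ completing $\delta_1,\ldots,\delta_n$ to a transcendence basis, and put $\Phi=(\delta,w):\NN\to\A^{n+m}$. We write $\tau_1,\ldots,\tau_n,w_1,\ldots,w_m$ for the coordinates on the target. The largest open set over which $\Phi$ is finite \'etale is nonempty and stable under scaling. So there is a nonzero homogeneous polynomial $\Delta$ over $k_0$, divisible by $\tau_1\cdots\tau_n$, such that
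\[
X=\Phi^{-1}(V_0)\longrightarrow V_0=\{\Delta\ne0\}
\]
is finite \'etale. In particular $\delta$ is smooth on $X$.

For a finite place $v$ of $k_0$, let $C_v$ be an algebraic closure of the completion. A plane over $C_v$ has \emph{good reduction} if all its Pl\"ucker coordinates have the same absolute value.

\begin{lem}
\label{le:sigma}
There is a finite set $\Sigma$ of finite places of $k_0$ such that the following holds for finite $v\notin\Sigma$. The nonzero coefficients of $\Delta$ are $v$-adic units. If $P=(L,L',h)\in X(C_v)$, and some multiple of $\Phi(P)$ is an integral vector at which $\Delta$ is a unit, then $L$ and $L'$ have good reduction.
\end{lem}

\begin{proof}
A ratio of two Pl\"ucker coordinates is a regular function on $X_k$, so it is integral over $k_0[\tau,w,\Delta^{-1}]$. It is unchanged by scaling $h$, so it satisfies a monic equation whose coefficients are homogeneous of degree $0$. Discard the finitely many places at which one of these equations has a denominator, or a nonzero coefficient of $\Delta$ is not a unit. At the remaining places, all the ratios are integral at $P$.
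\end{proof}

\subsection{The configuration variety}

Let $G$ be a finite quotient of the free group on $s_1,\ldots,s_n$. It defines an ordered hypergraph with vertex set $G$, having one edge $(gs_1,\ldots,gs_n)$ for each $g\in G$. We assume that no nontrivial reduced word of length at most $4n$ is trivial in $G$, and refer to this as \emph{large girth}. A cycle through $l$ edges in the vertex--edge incidence graph gives a reduced relation of length $2l$. So any $2n$ edges form a forest, and two edges share at most one vertex. Each vertex lies in $n$ edges.

Define
\[
\MM=\big\{(\tau,(P_g))\in\A^G\times X^G:\ \delta(P_g)=(\tau_{gs_1},\ldots,\tau_{gs_n})\text{ for all }g\big\},
\]
and let
\[
\psi:\MM\to\A^G\times(\A^m)^G,\qquad\psi(\tau,(P_g))=(\tau,(w(P_g))).
\]
On the target, let $q_g$ be the projection to the $n+m$ coordinates belonging to the edge $g$, and put $\Delta_g=\Delta\circ q_g$. Then $\psi$ is a finite \'etale cover of the open set $V$ where no $\Delta_g$ vanishes. The group $G$ acts on $\MM$ by left translation of the indices.

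Let $\Xi$ be the closed cone where more than $n$ of the $\Delta_g$ vanish. Each variable occurs in at most $n$ of the $\Delta_g$, so no irreducible polynomial divides more than $n$ of them. Hence $\Xi$ has codimension at least two.

\begin{prop}
\label{pr:irreducible}
The variety $\MM$ is geometrically irreducible.
\end{prop}

\begin{proof}
We work over $\C$. Recall that removing a hypersurface from a smooth connected variety induces a surjection of fundamental groups, whose kernel is normally generated by small loops around the components removed.

Let $\Gamma=\pi_1(V_0)$, and let $\Gamma_0$ be the kernel of the map $\Gamma\to\Z^n$ given by the winding numbers of $\tau_1,\ldots,\tau_n$. It is normally generated by loops around the components of $\Delta=0$ other than the hyperplanes $\tau_i=0$. We claim that $\Gamma_0$ acts transitively on a fiber of $X\to V_0$. Since $X$ is connected, this amounts to the surjectivity of $\pi_1(X)\to\Z^n$. That may be checked on the larger open subset of $\NN$ where no $\delta_i$ vanishes. For fixed $(L,L')$, the equations $\delta_i=0$ define distinct hyperplanes in the space of $h$, and small loops around them map to the standard basis of $\Z^n$. This proves the claim.

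It now suffices to show that the image of $\pi_1(V)\to\Gamma^G$ contains $\Gamma_0^G$, for then the smooth variety $\MM$ is connected. The projection to each factor is surjective, because $V$ is Zariski open in the product of $V_0$ with an affine space.

Let $D$ be an irreducible factor of $\Delta$ other than the $\tau_i$. It is homogeneous, so it involves some $w_j$ or at least two of the $\tau_i$. Since two edges share at most one vertex, $D\circ q_g$ does not divide $\Delta_{g'}$ for any $g'\ne g$. A small loop around a general point of $D\circ q_g=0$ therefore maps to a loop around $D=0$ in the factor $g$, and to the identity in all other factors. Conjugating such loops by $\pi_1(V)$, we obtain all of $\Gamma_0$ in the factor $g$.
\end{proof}

\subsection{Admissible configurations}

The next definition records the hypotheses of Proposition~\ref{pr:plane}, one place at a time.

\begin{defn}
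Let $v$ be a finite place of $k_0$. A family of planes $(L_g)_{g\in G}$ over $C_v$ is \emph{admissible} if there is $r:G\to\R_{>0}$ such that each $L_g$ contains a vector with $|x_i|=r(gs_i)$ for all $i$. A point of $\MM(C_v)$ is admissible if both $(L_g)$ and $(L_g')$ are.

At a real place, a point of $\MM(\R)$ is admissible if every $h_g$ is positive definite. At the place of our fixed embedding we also require some $L_g$ to meet $O$.
\end{defn}

The admissible points form an open set. It is stable under $G$, and at a finite place also under the local Galois group. The point of the next lemma is that admissibility survives a bounded amount of bad reduction.

\begin{lem}
\label{le:repair}
A family $(L_g)$ of transverse planes over $C_v$ is admissible if all but at most $n$ of them have good reduction.
\end{lem}

\begin{proof}
Start with the set $S$ of bad edges, and call a vertex covered if it lies in an edge of $S$. As long as some edge outside $S$ contains two covered vertices, add it to $S$. While $|S|\le2n$ the edges of $S$ form a forest, so each addition reduces the number of connected components. There were at most $n$ components at the start. So the process stops after fewer than $n$ additions. At that point $S$ is a forest, and every other edge contains at most one covered vertex.

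For each $g\in S$ choose a vector in $L_g$ with no zero coordinate. Since $S$ is a forest, we can rescale these vectors one after another so that they agree at shared vertices. Then rescale them all together so that their coordinates are integral. Define $r$ at a covered vertex to be the absolute value of the corresponding coordinate, and put $r=1$ elsewhere.

It remains to treat an edge $g\notin S$. The plane $L_g$ has good reduction, and we need a vector in it with one prescribed absolute value $|x_i|\le1$ and with all other coordinates units. Fix $j\ne i$. On $L_g$, each remaining coordinate is a combination of $x_i$ and $x_j$ with unit coefficients. So we may choose $x_i$ first, and then take for $x_j$ a unit avoiding finitely many residue classes.
\end{proof}

We can now choose $G$. It matters here that $\Sigma$ was defined without reference to $G$.

\begin{prop}
\label{pr:admissible}
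There is a group $G$ of large girth such that $\MM$ has an admissible point at every place of $k_0$. Moreover, let $v\notin\Sigma$ be finite and let $P\in\MM(C_v)$. If $\psi(P)$, scaled so that its largest coordinate is a unit, makes all but at most $n$ of the $\Delta_g$ units, then $P$ is admissible.
\end{prop}

\begin{proof}
The second assertion follows from Lemmas~\ref{le:sigma} and~\ref{le:repair}. It gives admissible points at every finite $v\notin\Sigma$, since the residue field of $C_v$ is infinite. Finitely many places remain.

We will use balanced families to label the hypergraph. Let $(y^a)_{a\in A}$ be a balanced family, and put $f(a)=y_1^a$. We can let the free group act on $A$, on the right, in such a way that $f(as_i)=y_i^a$. Suppose this action factors through $G$. Given $a_0\in A$, label each vertex $u\in G$ by $f(a_0u)$. Then the edge $g$ carries the tuple $y^{a_0g}$. Below we construct one balanced family for each remaining place, independently of $G$. Since free groups are residually finite, a single $G$ of large girth serves for all of them.

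Let $v$ be real. Let $X^+$ be the set of real points of $X$ with $h$ positive definite. Then $\delta(X^+)$ is open. Its closure contains $(|x_i|^2)_i$ for every $x\in Z(\C)$, since each pair $(L,aa^*)$ is a limit of points of $X^+$. So $\delta(X^+)$ is dense in the interior $I$ of the set of these vectors. By hypothesis $I$ contains a balanced family. The resulting labeling shows that the open set
\[
\{\tau\in\R^G:(\tau_{gs_i})_i\in I\text{ for all }g\}
\]
is nonempty. In it, each condition $(\tau_{gs_i})_i\in\delta(X^+)$ is open and dense, so they can all be met at once. At the distinguished place, we take $a_0$ to be the member coming from the interior of $|O|$. For the edge $g=1$ we then apply the same argument with $O$ in place of $Z(\C)$, using only the points of $X^+$ whose plane meets $O$.

Now let $v\in\Sigma$. For $r,r'\in\R_{>0}^n$, let $X(r,r')$ be the set of $(L,L',h)\in X(C_v)$ such that $L$ contains a vector with $|x|=r$ and $L'$ contains a vector with $|x'|=r'$. This set is open and stable under scaling $h$. Let $(r^a)_{a\in A}$ and $(r'^{\,b})_{b\in A'}$ be balanced families in the amoebas of the two conjugates of $Z$ over $C_v$. By \eqref{eq:rankone}, together with the density of the planes in $Z$ and of $X$ in $\NN$, there are points
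\[
P^{ab}\in X(r^a,r'^{\,b})\quad\text{with}\quad|\delta_i(P^{ab})|=r_i^a\,r_i'^{\,b}\quad\text{for all }i.
\]
Let $H\subset C_v$ be a local field containing all the $\delta_i(P^{ab})$, and let $U$ be its group of units. Since $\delta$ is open, there is an open subgroup $U_1\subset U$ such that
\begin{equation}
\prod_{i=1}^n u\,\delta_i(P^{ab})\,U_1\ \subset\ \delta\big(X(r^a,r'^{\,b})\big)\qquad\text{for all }a,b\text{ and all }u\in U,
\label{eq:box}
\end{equation}
where the product is a Cartesian product of cosets.

Consider the family, indexed by $(a,b,u)\in A\times A'\times U/U_1$, of $n$-tuples whose $i$th entry is
\[
\big(u\,\delta_i(P^{ab})\,U_1,\ r_i^a,\ r_i'^{\,b}\big).
\]
It is balanced. Indeed, the multiset of pairs $(r_i^a,r_i'^{\,b})$ does not depend on $i$, and as $u$ varies the first component runs once through the cosets of absolute value $r_i^ar_i'^{\,b}$. Replace each coset of $U_1$ by a fixed representative, and label the vertices of $G$. Each vertex $z$ receives a triple $(\tau_z,r(z),r'(z))$. By \eqref{eq:box}, for each edge $g$ there is a point
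\[
P_g\in X\big((r(gs_i))_i,(r'(gs_i))_i\big)\quad\text{with}\quad\delta(P_g)=(\tau_{gs_i})_i.
\]
This is an admissible point of $\MM(C_v)$.
\end{proof}

\section{Local-to-global for conjugate points}
\label{s:global}

\subsection{Totally real points}

Let $E_0$ be a totally real number field, let $E/E_0$ be a finite Galois extension, and let $T$ be a smooth geometrically irreducible variety over $E_0$. A \emph{local condition} at a real place $v$ is a nonempty open set $\Omega_v\subset T(\R)$. At a finite place it is a nonempty open Galois-stable set $\Omega_v\subset T(\bar E_{0,v})$. A point of $T$ over a finite extension $E_1$ \emph{satisfies} the condition if every $E_0$-embedding of $E_1$ into $\bar E_{0,v}$ carries it into $\Omega_v$.

We use the following theorem of Moret-Bailly \cite{MB89}, in the form given in \cite[Proposition 2.1]{HST10}.

\begin{thm}
\label{th:mb}
Suppose local conditions are given at finitely many places, including all the real ones. Then there are a totally real finite extension $E_1/E_0$, linearly disjoint from $E$, and a point of $T(E_1)$ satisfying them.
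\end{thm}

We have to satisfy conditions at every place. This can be done by restricting to a curve, provided the set to be avoided has codimension two. Let $\Xi\subset\A^N$ be a closed cone, given by homogeneous equations with integral coefficients. Say that a nonzero vector \emph{avoids $\Xi$ at $v$} if, once it is scaled so that its largest coordinate is a unit, one of the equations takes a unit value. By the Nullstellensatz, changing the equations or the linear coordinates, even over a finite extension, affects this notion at only finitely many places.

\begin{lem}
\label{le:sieve}
Let $\psi:T\to\A^N$ be \'etale, and let $\Xi\subset\A^N$ be a closed cone of codimension at least two. Suppose local conditions are given at all places. Suppose also that for all but finitely many $v$, the set $\Omega_v$ contains every point whose image avoids $\Xi$ at $v$. Then the conclusion of Theorem~\ref{th:mb} holds for all the conditions at once.
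\end{lem}

\begin{proof}
There is a dense open set $U\subset T\times T$, defined over $E_0$, with two properties. First, for $(a,b)\in U$ the vectors $\psi(a)$ and $\psi(b)$ span a plane meeting $\Xi$ only at the origin. This uses the codimension of $\Xi$. Second, the preimage $C_{ab}$ under $\psi$ of the affine line through $\psi(a)$ and $\psi(b)$ is a smooth geometrically irreducible curve. This is Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou83}.

Each $\Omega_v$ is Zariski dense, so it restricts to a local condition on any nonempty open subvariety. We apply Theorem~\ref{th:mb} three times. Each time we replace the base field by the totally real extension obtained, replace $E$ by the compositum, and lift the local conditions.

Let $S_0$ consist of the real places and the finitely many exceptional ones. First choose a point $a$ in the first projection of $U$ which satisfies the conditions in $S_0$. Since $\psi(a)\notin\Xi$, it satisfies all the conditions outside a finite set $S_1$. Next choose $b$, with $(a,b)\in U$, which satisfies the conditions in $S_1$ and at the real places. The curve $C_{ab}$ contains $a$ and $b$, so it meets $\Omega_v$ for every $v$.

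The equations of $\Xi$ have no common nonzero root on the span of $\psi(a)$ and $\psi(b)$. So outside a finite set $S_2$ of places, every nonzero vector of this span avoids $\Xi$. A point of $C_{ab}$ satisfying the conditions in $S_0\cup S_2$ therefore satisfies them all, and the third application provides one.
\end{proof}

\subsection{Proof of Theorem~\ref{th:hasse}}

Let $G$ be as in Proposition~\ref{pr:admissible}. Embed $G$ in a symmetric group, realize that group by a totally real Galois extension $E/k_0$, and put $E_0=E^G$. Let $T$ be the variety over $E_0$ with
\[
T(R)=\big\{(\tau,P):\ \tau\in R\otimes_{E_0}E,\ P\in X(R\otimes_{E_0}E),\ \delta_i(P)=s_i(\tau)\text{ for all }i\big\}.
\]
If $R$ is an $E$-algebra, then $R\otimes_{E_0}E=R^G$ by $r\otimes e\mapsto(r\,g(e))_g$, and this identifies $T(R)$ with $\MM(R)$. So $T$ is the twist of $\MM$ by $E/E_0$. It is smooth, and it is geometrically irreducible by Proposition~\ref{pr:irreducible}.

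The map $\psi$ becomes the \'etale map $(\tau,P)\mapsto(\tau,w(P))$ from $T$ to the affine space $\Res_{E/E_0}\A^{1+m}$. The cone $\Xi$ is stable under $G$, so it descends to that space. The sets of admissible points are stable under $G$ and the local Galois groups, so they define local conditions on $T$. At the real places we use here that $E$ is totally real, so that $T(\R)=\MM(\R)$. By Proposition~\ref{pr:admissible}, the hypotheses of Lemma~\ref{le:sieve} hold.

We obtain a totally real field $E_1$, linearly disjoint from $E$ over $E_0$, and a point of $T(E_1)$ which is admissible everywhere. Put $K=(E_1\otimes_{E_0}E)\otimes_{k_0}k$. This is a CM field, on which $G$ acts faithfully by $k$-automorphisms. Our point consists of $\tau\in K$, a plane $L\in\FF(K)$, and a Hermitian matrix $h$ with $b_ihb_i^*=s_i(\tau)$.

Admissibility at the real places says that $h$ is positive definite in every embedding. Admissibility at the finite places says that for each $\iota:K\to\bar\Q_p$ the family $(\iota gL)_{g\in G}$ is admissible. Choosing one $\iota$ in each $G$-orbit of embeddings, we obtain the function $r$ required in Proposition~\ref{pr:plane}. So the conjugate points in $L\otimes\bar k$ include the nonzero elements of a spanning $k$-vector space. They are therefore Zariski dense in $L$. Since $k$ is dense in $\C$, they are also dense in $L$ in every complex embedding.

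Let $Z'$ be a proper closed subset of $Z$. Enlarging it, we may assume it is defined over $k$. We could have shrunk $\FF$ at the outset so that none of its planes lies in $Z'$, and then $L$ contains conjugate points outside $Z'$. This proves Zariski density. Finally, admissibility at the distinguished real place gives a $k$-embedding $K\to\C$ under which $L$ meets $O$. So $O$ contains a conjugate point. \qed

\section{Proof of Theorem~\ref{th:main}}
\label{s:proof}

Let $Z\subset\A^n$ and $Y\subset\P^{n-1}$ be defined by $F=0$. The inequality $n\ge d+3$ is needed only in the following lemma, which collects standard facts about lines on hypersurfaces.

\begin{lem}
\label{le:lines}
The cone $Z$ is swept out by planes, over $\Q$.
\end{lem}

\begin{proof}
The lines in $Y$ through a point $y$ form a subscheme of $\P^{n-2}$ cut out by $d$ equations. Since $d<n-2$, this scheme is nonempty and connected. For general $y$ every line through $y$ is free, so the scheme is smooth \cite[II.3.5, II.3.10, II.3.11]{Kol96}, and hence geometrically irreducible. It follows that the lines through the generic point of $Y$ have as their closure a geometrically irreducible subvariety of the Grassmannian, defined over $\Q$, whose members cover $Y$.

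We must show that one of these lines is transverse, that is, misses every set $Y\cap\{x_i=x_j=0\}$. Each such set has codimension two in $Y$. Otherwise $F=x_iA+x_jB$ for forms $A,B$ of degree $d-1\ge1$, and $Y$ would be singular along $x_i=x_j=A=B=0$, which is nonempty since $n\ge5$. The general deformation of a free line misses any given set of codimension two \cite[II.3.7]{Kol96}, and such deformations pass through a general point of $Y$. So we may take $\FF$ to be the open set of transverse members of our family.
\end{proof}

Suppose the two conditions of the theorem hold. We verify the hypotheses of Theorem~\ref{th:hasse} over $k=\Q(\sqrt{-1})$. At the archimedean place they follow from Proposition~\ref{pr:local}, for any nonempty open set $O\subset Z(\C)$.

Let $v$ lie over $p$, and let $\bar F\ne0$ be the reduction of $F$. Every zero of $\bar F$ over $\bar\F_p$ lifts to a zero of $F$ over $\bar\Q_p$. To see this, lift it to an integral vector $x$, and choose an integral vector $y$ with $F(y)$ a unit. The polynomial $F(x+ty)$ has unit leading coefficient and non-unit constant term, so it has a root with $|t|<1$.

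If $\bar F$ is not a monomial, it has a zero with no vanishing coordinate. Then $\Am_v$ contains $(1,\ldots,1)$, which is a balanced family on its own. If $\bar F$ is a monomial, then by the first condition it involves at least two variables, so it vanishes at every standard basis vector. Lifting these zeros, we see that Proposition~\ref{pr:local} applies.

By Theorem~\ref{th:hasse}, every nonempty open subset of $Z(\C)$ contains a conjugate point over $k$. Such a point is also a conjugate point over $\Q$. This proves density for the complex topology, and hence for the Zariski topology.

We turn to necessity. As observed in the introduction, given $i$ and an absolute value on $\bar\Q$, every conjugate point has a Galois conjugate $x$ with $|x_i|=\max_j|x_j|$. If $F\equiv cx_i^d\pmod p$, then $p\nmid c$, and such a point has $|F(x)|_p=|x_i|_p^d\ne0$. So the first condition is necessary.

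Suppose the second condition fails, say for $i=1$. Let $x$ be a complex zero of $F$ with $|x_1|=\max_j|x_j|=1$. Assume first that $|x_j|<1$ for some $j$. For $0<\rho<1$, the polynomial
\[
z\mapsto F(x_1,\rho x_2,\ldots,\rho x_{j-1},z,\rho x_{j+1},\ldots,\rho x_n)
\]
has no root in the open unit disc. Its limit as $\rho\to1$ has the root $x_j$, so by Hurwitz's theorem the limit vanishes identically. Thus $\partial_jF(x)=0$. If instead all the $|x_j|$ equal $1$, then $x$ is a zero of
\[
F^*=(x_1\cdots x_n)^d\,F(1/x_1,\ldots,1/x_n),
\]
because $F$ has real coefficients. In either case $x$ is a zero of the form $F^*\prod_j\partial_jF$. This form has rational coefficients, so it vanishes at every conjugate point of $Z$.

It remains to check that the irreducible form $F$ divides none of the factors. The $\partial_jF$ are nonzero, by nonsingularity, and have degree less than $d$. If $F$ divided $F^*$, the points of $Z$ with nonzero coordinates would be stable under inverting all coordinates. By Lemma~\ref{le:lines}, some such point has $|x_1|$ strictly smaller than the other $|x_j|$. Its inverse would have $|x_1|$ strictly the largest, contrary to our assumption. So the conjugate points lie in a proper closed subset of $Z$, and the proof is complete. \qed

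\begin{thebibliography}{EMT03}

\bibitem[BDS95]{BDS95}
G.~Baron, M.~Drmota and M.~Ska{\l}ba, Polynomial relations between polynomial roots, \emph{J. Algebra} 177 (1995), 827--846.

\bibitem[Dub07]{Dub07}
A.~Dubickas, Multiplicative relations with conjugate algebraic numbers, \emph{Ukra\"{\i}n. Mat. Zh.} 59 (2007), 890--900.

\bibitem[EH25]{EH25}
J.~S. Ellenberg and W.~Hardt, Smyth's conjecture and a non-deterministic Hasse principle, arXiv:2503.15833 (2025).

\bibitem[EMT03]{EMT03}
M.~Einsiedler, R.~Mouat and S.~Tuncel, When does a submodule of $(\R[x_1,\ldots,x_k])^n$ contain a positive element?, \emph{Monatsh. Math.} 140 (2003), 267--283.

\bibitem[Gir97]{Gir97}
K.~Girstmair, On quadratic relations between roots of polynomials, \emph{J. Algebra} 188 (1997), 692--700.

\bibitem[HST10]{HST10}
M.~Harris, N.~Shepherd-Barron and R.~Taylor, A family of Calabi--Yau varieties and potential automorphy, \emph{Ann. of Math.} 171 (2010), 779--813.

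\bibitem[HY22]{HY22}
W.~Hardt and J.~Yin, Linear relations among Galois conjugates over $\F_q(t)$, \emph{Res. Number Theory} 8 (2022); arXiv:2103.10612.

\bibitem[Jou83]{Jou83}
J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progress in Mathematics 42, Birkh\"auser, 1983.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[MB89]{MB89}
L.~Moret-Bailly, Groupes de Picard et probl\`emes de Skolem II, \emph{Ann. Sci. \'Ecole Norm. Sup.} 22 (1989), 181--194.

\bibitem[P\'ol28]{Pol28}
G.~P\'olya, \"Uber positive Darstellung von Polynomen, \emph{Vierteljschr. Naturforsch. Ges. Z\"urich} 73 (1928), 141--145.

\bibitem[Smy86]{Smy86}
C.~J. Smyth, Additive and multiplicative relations connecting conjugate algebraic numbers, \emph{J. Number Theory} 23 (1986), 243--254.

\end{thebibliography}

\end{document}
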